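# Supersingular representations and the finiteness property FP_r

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension and $k$ an algebraically closed field of characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive group, with centre $Z$, Lie algebra $\mathfrak g$ and semisimple $F$-rank $r$. Representations are smooth and over $k$.

Call a representation *standard* if it is a finite sum of representations $\operatorname{ind}_K^G W$, with $K$ compact open and $\dim W<\infty$. A representation $\pi$ is *of type* $\mathrm{FP}_m$ if there is an exact sequence
$$V_m\to\cdots\to V_0\to\pi\to0$$
with all $V_i$ standard. Thus $\mathrm{FP}_1$ means finitely presented. If $\pi$ has a central character, inducing from $KZ$ instead of $K$ gives the same notion (§2.2).

Call $\pi$ *principal* if it has finite length and each constituent is a subquotient of some $\operatorname{Ind}_B^G\sigma$, where $B$ is a minimal parabolic and $\dim\sigma<\infty$. For admissible $\pi$, let $\delta(\pi)$ be its Gelfand–Kirillov (canonical) dimension.

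### Previous results

Irreducible admissible representations of $\mathrm{GL}_2(\mathbb Q_p)$ are finitely presented [BL, Br]. Supersingular representations of $\mathrm{GL}_2(F)$ are not when $F\ne\mathbb Q_p$. This is due to Schraen [Sc] for quadratic $F$ and to Wu [Wu] in general, after Hu [Hu] had treated fields of characteristic $p$.

Still for $\mathrm{GL}_2(F)$, Vignéras [Vi] showed that admissible finitely presented representations have finite length and finitely presented subquotients. Shotton [Sh] showed that finitely presented representations form an abelian category, so $\mathrm{FP}_1=\mathrm{FP}_\infty$. Together these results give Theorem A below for $\mathrm{GL}_2(F)$.

For $\mathrm{GL}_n$, Ollivier [Ol] constructed resolutions of principal series, and [F+] proves that certain universal supersingular modules are not admissible. I know of no previous analogue of Wu's theorem for a simple group not isogenous to $\mathrm{SL}_2$.

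### New results

Consider the condition

$$(*)\qquad \dim_{\mathbb Q_p}(\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha})\ge2\quad\text{for every simple relative root }\alpha .$$

It holds for **every** $G$ if $F\neq\mathbb Q_p$. Over $\mathbb Q_p$ it holds, for example, for $\mathrm U(2,1)$ and for $\mathrm{GL}_n(D)$ with $D$ a noncommutative division algebra.

**Theorem A.** *Assume $(*)$. For an admissible representation $\pi$ of $G$, the following are equivalent:*

1. *$\pi$ is of type $\mathrm{FP}_r$;*
2. *$\pi$ is of type $\mathrm{FP}_\infty$;*
3. *$\pi$ is principal.*

The conclusion fails whenever $(*)$ fails (Remark 6.1). For supersingular representations we can go further.

**Theorem B.** *Let $G$ be arbitrary with $r\geq1$, and let $\pi$ be irreducible, admissible, supersingular and of type $\mathrm{FP}_r$. Then $F=\mathbb Q_p$, every isotropic simple factor of the simply connected cover of the derived group is a split $\mathrm{SL}_n$ or $\mathrm{Sp}_{2n}$, and $\delta(\pi)=r$.*

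In particular:

* In semisimple rank one, no supersingular representation is finitely presented unless the isotropic factor is $\mathrm{SL}_2(\mathbb Q_p)$.
* If $F\neq\mathbb Q_p$ and $n\ge2$, no supersingular representation of $\mathrm{GL}_n(F)$ is of type $\mathrm{FP}_{n-1}$. So none is resolved by a finite-dimensional coefficient system on the building.

The case $n=2$ is Wu's theorem, since a finitely presented irreducible representation of $\mathrm{GL}_2(F)$ with central character is admissible by [Hu].

The proofs use a mod $p$ Bernstein inequality.

**Theorem C.** *Let $G$ be simply connected, $F$-simple and isotropic. Let $K\subset G$ be compact open, and let $Q$ be a finitely generated $k[[K]]$-module with $\dim_kQ=\infty$. Then $\delta(Q)\geq r$. Moreover $\delta(Q)\ge r+1$ unless $G$ is $\mathrm{SL}_{r+1}(\mathbb Q_p)$ or $\mathrm{Sp}_{2r}(\mathbb Q_p)$.*

The best previous bound I know for arbitrary such modules is Timmins's $\delta(Q)\geq2$, for split groups over $F\ne\mathbb Q_p$ [Ti]. For coefficients of characteristic zero see [AW].

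Two questions are left open. I do not decide whether supersingular representations can be $\mathrm{FP}_m$ for $1\le m<r$. Nor do I exclude the case $\delta(\pi)=r\ge2$ of Theorem B for $\mathrm{SL}_{r+1}(\mathbb Q_p)$ and $\mathrm{Sp}_{2r}(\mathbb Q_p)$.

**Method.** We compare a resolution of $\pi$ with its completion at infinity. The difference is built from parabolic inductions, and what remains has dimension at most $r$, the dimension of the building (§4). This is modelled on the use of the boundary of the building in Schneider–Stuhler duality [SS]. Theorem C (§5) gives the opposite inequality.

## 2. Preliminaries

### 2.1. Results used

By a *uniform* group we mean $K=\exp L$, where $L$ is a $\mathbb Z_p$-Lie lattice with $[L,L]\subset p^2L$ and $\exp$ is the exponential series in a fixed faithful representation. Then $\exp L\cap\exp L'=\exp(L\cap L')$.

**(Q1)** [La, SW, Ve, AB] Let $K=\exp L$ be uniform of dimension $d$.

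* The ring $\Lambda=k[[K]]$ is noetherian and local, with maximal ideal $\mathfrak m$, and $\operatorname{gr}_{\mathfrak m}\Lambda=\operatorname{Sym}(k\otimes L)$.
* $K$ is a Poincaré duality group of dimension $d$, and $H^*(K,k)=\bigwedge^*\operatorname{Hom}(L,k)$, naturally in $L$.
* For $Q\ne0$ finitely generated, $\dim_k Q/\mathfrak m^nQ\asymp n^{\delta(Q)}$ with $\delta(Q)$ an integer. The dimension $\delta$ of an extension is the maximum of those of its two ends, and $\delta(\operatorname{Ext}^{d-j}_\Lambda(Q,\Lambda))\le j$.

A representation $\pi$ is admissible exactly when its dual $\pi^\vee$ is finitely generated over $\Lambda$, and we put $\delta(\pi)=\delta(\pi^\vee)$. So admissible representations are artinian and form a Serre subcategory.

Call a complex *admissible* if its cohomology is bounded and admissible. For a cohomologically bounded complex $C$ this is equivalent to $\dim H^*(K,C)<\infty$, by induction from the lowest degree. Likewise, a cohomologically bounded complex of pseudocompact $\Lambda$-modules with finite-dimensional $H^*(K,-)$ has finitely generated cohomology. Here one inducts from the highest degree, using $H^d(K,Q)=Q_K$ and Nakayama's lemma.

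**(Q2)** [AHHV] An irreducible admissible representation is supersingular if and only if it is not a subquotient of any $\operatorname{Ind}_P^G\sigma$ with $P$ proper and $\sigma$ irreducible admissible.

Let $\sigma$ be an irreducible finite-dimensional representation of $B$. It extends to a largest parabolic $P(\sigma)$. There are irreducible representations $I(\sigma,P)$, for $B\subset P\subset P(\sigma)$, such that $\operatorname{Ind}_P^G\sigma$ has composition factors $I(\sigma,P')$ for $P\subset P'\subset P(\sigma)$, each occurring once.

We also note that if an irreducible $\pi$ is a subquotient of $\operatorname{Ind}_P^G\sigma$ with $\sigma$ admissible, then $\sigma$ can be taken irreducible. Indeed, replace $\sigma$ by a minimal subrepresentation with this property. It is finitely generated, because induction commutes with unions. Now divide by a maximal proper subrepresentation.

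**(Q3)** If $G$ is simply connected, simple and isotropic, it has a torsion-free cocompact lattice $\Gamma$ with $H_r(\Gamma,k)\neq0$.

Indeed, cocompact lattices exist [BH], and they are residually finite and virtually torsion-free. They have nonzero Euler characteristic [Se] and no rational homology in degrees $0<i<r$ [Ca]. Pass to a torsion-free subgroup of finite index with $|\chi(\Gamma)|\ge2$.

### 2.2. Finite type

Smooth representations are modules over the ring $\Lambda(G)=k[G]\otimes_{k[K]}k[[K]]$, which is free on either side over $k[[K]]$ for each compact open $K$ (see [Sh]). Since $k[[K]]$ and $\Lambda(KZ)$ are noetherian, compact inductions of finite-dimensional representations from $K$ or $KZ$ are $\mathrm{FP}_\infty$ as $\Lambda(G)$-modules. By Schanuel's lemma, our $\mathrm{FP}_m$ is therefore the usual $\mathrm{FP}_m$ over $\Lambda(G)$.

A cohomologically bounded complex of smooth representations is *of finite type* if it is pseudo-coherent over $\Lambda(G)$. This class is closed under cones and direct summands. Killing the top cohomology repeatedly, one sees that such a complex is quasi-isomorphic to a bounded-above complex of finite sums of representations $k[G/K]$, with the groups $K$ as small as we wish.

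**Lemma 2.1.** *Let $G$ be semisimple and simply connected, and $\pi$ a smooth representation.*

1. *If $\dim\pi<\infty$, then $\pi$ is $\mathrm{FP}_\infty$.*
2. *$\operatorname{Ext}^i_G(\pi,C_c^\infty(G))=0$ for $i>r$.*
3. *If $\pi$ is $\mathrm{FP}_r$, then it is $\mathrm{FP}_\infty$.*

*Proof.* Tensor $\pi$ with the chain complex of the building. This gives a resolution $\mathcal R_\bullet\to\pi$ of length $r$ whose terms are finite sums of representations $\operatorname{ind}_K^G\pi$. This proves (1). It also proves (2), because $C_c^\infty(G)$ is injective over each compact open $K$.

For (3) we adapt Åberg's argument for amalgams [Åb]. The case $r=0$ is clear. By [BE], a finitely presented module is $\mathrm{FP}_m$ if and only if $\operatorname{Tor}_i(\Pi,-)$ vanishes on it for $1\le i<m$ and all products $\Pi=\prod\Lambda(G)$.

As $k[[K]]$ is noetherian, $\Pi$ is flat over it. So $\Pi\otimes_{\Lambda(G)}\mathcal R_\bullet$ computes $\operatorname{Tor}_*(\Pi,\pi)$, which therefore vanishes above degree $r$. The map
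$$\Pi\otimes_{k[[K]]}W\to\prod\big(\Lambda(G)\otimes_{k[[K]]}W\big)$$
is bijective for finitely generated $W$, hence injective for all $W$. So $\Pi\otimes\mathcal R_\bullet$ embeds in $\prod\mathcal R_\bullet$, and $\operatorname{Tor}_r(\Pi,\pi)=0$ as well. ∎

Let $\iota:G'\to G$ come from the simply connected cover of the derived group. Its kernel is finite, and $Z\iota(G')$ is open, normal and of finite index.

**Lemma 2.2.**

1. *A finitely generated admissible representation of $G$ is admissible over $G'$. It is $\mathrm{FP}_m$ (respectively principal) over $G$ if and only if it is so over $G'$.*
2. *An admissible complex of finite type over $G$ is admissible and of finite type over $G'$.*
3. *An irreducible admissible supersingular representation of $G$ restricts to a finite direct sum of such representations of $G'$.*

*Proof.* In each case an open subgroup of $Z$ acts trivially on the representation, or on the cohomology. So admissibility passes to $G'$.

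Write $Z=Z^0\times A$, with $Z^0$ compact and $A$ free abelian with basis $(a_i)$. Let $\mathbf f=(f_i(a_i))_i$ with the $f_i$ nonzero polynomials. For $V=k[G/K]$, the restriction of $V$ to $A\times G'$ is a finite sum of modules $k[A]\otimes k[G'/K']$. So the Koszul complex $\operatorname{Kos}(\mathbf f,V)$ resolves $V/\mathbf fV$, which is standard over $G'$ and $\mathrm{FP}_\infty$ over $G$.

Let $C$ be as in (1) or (2). Its endomorphism algebra in the derived category is finite-dimensional, so we may choose $\mathbf f$ vanishing there. Then $C$ is a direct summand of $\operatorname{Kos}(\mathbf f,C)$. Resolving $C$ by sums of the $k[G/K]$ shows that $\mathrm{FP}_m$ and finite type pass to $G'$. Conversely, suppose the representation in (1) is $\mathrm{FP}_m$ over $G'$. By Schanuel's lemma it has a resolution up to degree $m$ by finite sums of modules $V/\mathbf fV$. So it is $\mathrm{FP}_m$ over $G$.

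Let $\pi$ be irreducible admissible. By Clifford theory, $\pi|_{G'}$ is a finite sum of irreducibles. Suppose one of them is a subquotient of $\operatorname{Ind}_{P'}^{G'}\sigma'$, with $\sigma'$ irreducible admissible. Extend $\sigma'$ to $Z\iota(P')$ by the central character of $\pi$. Then $\pi$ is a subquotient of $\operatorname{Ind}_P^G\operatorname{Ind}_{Z\iota(P')}^P\sigma'$. Together with $(\operatorname{Ind}_B^G\sigma)|_{G'}=\operatorname{Ind}_{B'}^{G'}\sigma$ and (Q2), this proves the remaining assertions. ∎

## 3. Parabolic induction and Jacquet functors

In §§3–4, $G$ is semisimple and simply connected.

Fix a maximal split torus and simple roots $\Delta$. For $\alpha\in\Delta$, let $z_\alpha$ be the value at $p$ of a cocharacter that is a positive multiple of the fundamental coweight. For $I\subset\Delta$, let $A_I^+$ and $A_I$ be the monoid and the group generated by the $z_\alpha$ with $\alpha\in I$. An element of $A_I^+$ is *deep* if all its exponents are large.

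Let $P=P_I=MN$ be the standard parabolic whose Levi $M$ is the centralizer of $A_I$, and let $\bar P=M\bar N$ be its opposite. Deep elements contract $N$ and expand $\bar N$. The parabolic $P_I$ is proper when $I\ne\emptyset$.

Fix a Lie lattice $L\subset\mathfrak g$ that is the sum of its intersections with the weight spaces. For $c\geq a\gg0$ the group
$$K_{a,c}=\exp\big(p^a(L\cap\operatorname{Lie}P)\oplus p^c(L\cap\operatorname{Lie}\bar N)\big)=N_aM_a\bar N_c$$
is uniform. Put $K_a=K_{a,a}$ and $P_a=N_aM_a$.

The next lemma is a variant of the known comparisons between compact and parabolic induction [He, Ol].

**Lemma 3.1.** *If $\tau$ is an $\mathrm{FP}_\infty$ representation of $M$ on which $A_I$ acts by a character $\lambda$, then $\operatorname{Ind}_{\bar P}^G\tau$ is $\mathrm{FP}_\infty$. Consequently, principal representations of any reductive group are $\mathrm{FP}_\infty$.*

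*Proof.* The representation $\tau$ has a resolution by finite sums of the $\operatorname{ind}_{M_aA_I}^M\lambda$. So we may assume $\tau$ is one of these. Put $K=K_a$. The monoid $A_I^+$ acts on $k[G/K]$ by
$$T_z[gK]=\sum_{n\in N_a/zN_az^{-1}}[gnzK].$$
The map
$$\beta:k[G/K]\to C_c^\infty(G/M_a\bar N)=\operatorname{Ind}_{\bar P}^Gk[M/M_a],\qquad [gK]\mapsto 1_{gK\bar N},$$
takes $T_z$ to right translation by $z$. We claim that $\beta$ becomes bijective after inverting the $T_z$.

Fix a compact $\Omega\subset G$ and put $K^z=zKz^{-1}$. Suppose $gK^z\bar N$ meets $g'K^z\bar N$, with $g,g'\in\Omega$. Then $g^{-1}g'=nm\bar nn'$ with $n,n'\in zN_az^{-1}$ and $m\in M_a$. So $\bar n$ lies in a compact set independent of $z$. For deep $z$ it follows that $gK^z=g'K^z$.

Thus, for deep $z$, distinct cosets $gzK$ with $g\in\Omega$ have images with disjoint supports. Hence $\beta(f)=0$ implies $T_zf=0$ for deep $z$. Also, any given function in the target is constant on the sets $gK^z\bar N$ for deep $z$. This proves the claim.

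The $T_{z_\alpha}$ act invertibly on the homology of the Koszul complex of $(T_{z_\alpha}-\lambda(z_\alpha))_{\alpha\in I}$ on $k[G/K]$. By the claim, this complex resolves $\operatorname{Ind}_{\bar P}^G\tau$.

Finite-dimensional representations of $M$ are $\mathrm{FP}_\infty$ by Lemmas 2.1 and 2.2. So each $I(\sigma,P)$ in (Q2) is $\mathrm{FP}_\infty$, by descending induction on $P$. Lemma 2.2 extends this to reductive groups. ∎

For a smooth $P$-representation $W$ put
$$j(W)=\varinjlim_{N_0}W^{N_0},$$
where $N_0$ runs over increasing compact open subgroups of $N$ and the transition maps are traces. This is a smooth $M$-representation. Let $J_P=Rj$. We have $R^ij(W)=\varinjlim H^i(N_0,W)$, which vanishes for $i>\dim_{\mathbb Q_p} N$.

Taking $N_0=z^{-1}N_az$ gives
$$j(W)^{M_a}=W^{P_a}[U^{-1}],\qquad U_z=\sum_{n\in N_a/zN_az^{-1}}nz\quad(z\in A_I^+),\tag{3.1}$$
where $[U^{-1}]$ means inverting all the $U_z$. So $J_P$ is a form of Emerton's derived ordinary parts, and the admissibility argument below is his [Em].

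**Lemma 3.2.** *$J_P$ takes admissible complexes of $G$-representations to admissible complexes of $M$-representations. It also preserves finite type.*

*Proof.* In a smooth $G$-representation, each $P_a$-fixed vector is fixed by some $K_{a,c}$. So $U_z$ sends it to a $K_a$-fixed vector when $z$ is deep. Applying this and (3.1) to an injective resolution gives
$$H^*(M_a,J_PC)=H^*(K_a,C)[U^{-1}].$$
This proves the first assertion.

Since $P\backslash G$ is compact, $k[G/K]$ restricts to a finite sum of modules $k[P/P_0]$ with $P_0$ compact open in $P$. Let $M_0$ be the image of $P_0$ in $M$. Shapiro's lemma on each $N$-orbit gives
$$R^ij(k[P/P_0])=\operatorname{ind}_{M_0}^MH^i(N\cap P_0,k),$$
which is standard. The second assertion follows, since $j$ has finite cohomological dimension. ∎

## 4. The upper bound

**Proposition 4.1.** *Let $C$ be a complex of finite type with $H^i(C)=0$ for $i<0$. Assume that $J_PC$ is admissible for every proper standard $P$. Then $C$ is admissible, and $H^0(C)$ has a subrepresentation $\pi_0$ such that:*

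1. *$\delta(H^0(C)/\pi_0)\le r$;*
2. *$\pi_0$ has a finite filtration whose graded pieces are subquotients of representations $\operatorname{Ind}_{\bar P}^GH^i(J_PC)$ with $P$ proper.*

*Proof.* Represent $C$ by a bounded-above complex with terms $V=k[Y]$, where each $Y$ is a finite disjoint union of sets $G/K_b$. We construct complexes functorially in $V$ and extend them to $C$ by direct-sum totalization. A natural map that is a quasi-isomorphism for every $V$ is then one for $C$.

We use three geometric facts.

* **(C1)** $G=\Omega A_\Delta^+\Omega$ for some compact $\Omega$.
* **(C2)** For compact $\Omega$, the set of $z'z^{-1}$ with $z,z'\in A_\Delta^+$ and $z'\in\Omega z\Omega$ is finite.
* **(C3)** Suppose $h_n\to h$ in $G$, all exponents of $z_n\in A_I^+$ tend to infinity, and $z_n^{-1}h_nz_n$ is bounded. Then $h\in\bar P_I$.

The first two follow from the Cartan decomposition. For (C3), consider the line $\det\operatorname{Lie}\bar N$ in $\bigwedge^{\dim N}\mathfrak g$. It is the lowest weight space for $A_I$, and its stabilizer is $\bar P$. If $v$ spans this line, boundedness forces all other weight components of $h_nv$ to tend to zero.

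**Step 1: support conditions.** A subset of $Y$ has *type $I$* if it lies in $\Omega A_I^+Y_0$, with $\Omega\subset G$ compact and $Y_0\subset Y$ finite. By (C2),
$$\text{a subset of }\Omega A_I^+Y_0\text{ of type }I'\text{ lies in }\Omega A_{I\cap I'}^+Y_1\text{ for some finite }Y_1.\tag{4.1}$$

Let $\mathcal C^n$ be the space of locally constant functions $G^{n+1}\to k$, with the diagonal action and the homogeneous cochain differential. For a compact subgroup $H$ and an $H$-stable $\Sigma\subset Y$,
$$H^*\big(\operatorname{Map}(\Sigma,\mathcal C^\bullet)^H\big)=\prod_{y\in H\backslash\Sigma}H^*(H_y,k).\tag{4.2}$$

Let $\mathcal S_I(V)$ be the complex of maps $Y\to\mathcal C^\bullet$ that have support of type $I$ and are fixed by an open subgroup of $G$. A $G$-map $k[Y]\to k[Y']$ is a matrix supported on finitely many $G$-orbits. Such a matrix has finite rows and columns, and takes $\Omega A_I^+Y_0$ into some $\Omega A_I^+Y_0'$. So $\mathcal S_I$ is a functor.

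By (4.2), $V\to\mathcal S_\emptyset(V)$ is a quasi-isomorphism. By (4.1), the filtration of $\mathcal S_\Delta$ by the sums $\sum_{|I|\le n}\mathcal S_I$ has graded pieces
$$\bigoplus_{|I|=n}\partial_I,\qquad \partial_I=\mathcal S_I\Big/\sum_{I'\subsetneq I}\mathcal S_{I'}.$$

Each term of $\mathcal S_I$ is injective over any compact open $K$. Indeed, a continuous $K$-equivariant map $G\to K$ makes it an equivariant $C^\infty(K)$-module, so it is induced from the trivial subgroup.

In Steps 2–4 we fix $I\neq\emptyset$, write $P=P_I$ and $A^+=A_I^+$, and prove
$$H^i(\partial_IC)\cong\operatorname{Ind}_{\bar P}^GH^{i+|I|}(J_PC).\tag{4.3}$$
Call a set *negligible* if it is a finite union of sets of types $I'\subsetneq I$.

**Step 2: $D=\partial_I(V)$ is induced.** Let $o$ be the base point of $G/\bar P$. For a compact open $\mathcal U\subset G/\bar P$, let $D(\mathcal U)$ be the image in $D$ of the maps supported in some $\Omega A^+Y_0$ with $\Omega o\subset\mathcal U$.

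If $\Omega o\cap\Omega'o=\emptyset$, then $\Omega A^+Y_0\cap\Omega'A^+Y_0$ is negligible. Otherwise (C2) gives $g_n\in\Omega$, $g_n'\in\Omega'$ and arbitrarily deep $z_n$ with $z_n^{-1}g_n^{-1}g_n'z_n$ bounded, contradicting (C3).

We can also cut a map along sets stable under a small open subgroup. Hence $D(\mathcal U\sqcup\mathcal U')=D(\mathcal U)\oplus D(\mathcal U')$. So $D$ is a complex of smooth equivariant $C^\infty(G/\bar P)$-modules. Therefore $D=\operatorname{Ind}_{\bar P}^GD_o$, where $D_o$ is the stalk at $o$.

There is a parallel construction for $P$. For $I'\subset I$, let $\mathcal T_{I'}(V)$ be the complex of maps $Y\to\mathcal C^\bullet$ that are fixed by an open subgroup of $P$ and supported in some $\Omega A_{I'}^+Y_0$ with $\Omega\subset P$ compact. As before, its terms are injective over compact open subgroups of $P$, hence $j$-acyclic, and $V\to\mathcal T_\emptyset(V)$ is a quasi-isomorphism.

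Put $D'=\mathcal T_I/\sum_{I'\subsetneq I}\mathcal T_{I'}$. The argument just given identifies $D'$ with the compactly supported sections of an equivariant sheaf on $Po\cong N$. Thus $D'=\operatorname{ind}_M^PD'_o$. Summation over $N/N_0$ then gives an $M$-isomorphism
$$j(D')\cong D'_o.\tag{4.4}$$

**Step 3: comparison of stalks.** If $\bar\Omega\subset\bar P$ is compact, then $\bigcup_{z\in A^+}z^{-1}\bar\Omega z$ is bounded. Hence $\bar\Omega A^+Y_0\subset A^+Y_1$ for a finite $Y_1$. So over $Po$ the two support conditions agree, and we get an $M$-equivariant map $D_o\to D'_o$. We show that it is a quasi-isomorphism.

Consider maps supported in some $P_aA^+Y_0$, modulo those with negligible support. Let $D_{a,c}$ be the complex formed from the $K_{a,c}$-invariant maps, and $D'_a$ the one formed from the $P_a$-invariant maps. The sets $P_ao$ are a neighbourhood basis of $o$, so
$$D_o=\varinjlim_a\varinjlim_cD_{a,c},\qquad D'_o=\varinjlim_aD'_a.$$

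Fix $a$ and $Y_0$. After discarding a negligible set, we need only consider the orbits of points $y\in zY_0$ with $z$ so deep that $\bar N_a$ fixes $y$. For every $c\geq a$ we then have $K_{a,c}y=P_ay$.

The stabilizer $(P_a)_y$ is uniform, say with Lie lattice $L'$. The stabilizer $(K_{a,c})_y$ is uniform with Lie lattice $L'\oplus p^c(L\cap\operatorname{Lie}\bar N)$. By (Q1), the restriction
$$H^*((K_{a,c})_y,k)\to H^*((P_a)_y,k)$$
is surjective, and its kernel dies in $H^*((K_{a,c+1})_y,k)$. This holds for all these $y$ simultaneously. By (4.2), the map $\varinjlim_cD_{a,c}\to D_a'$ is a quasi-isomorphism, as required.

**Step 4: computation of the stalk.** The sequence of signed inclusions
$$0\to\mathcal T_\emptyset\to\bigoplus_{|I'|=1}\mathcal T_{I'}\to\cdots\to\mathcal T_I\to D'\to0\tag{4.5}$$
is exact. To see this, take finitely many elements of its terms, all fixed by a compact open $P_0\subset P$. For $y$ in the union of their supports, let $I(y)$ be the intersection of those $I'$ for which $y$ lies in the support of one of the chosen elements of $\mathcal T_{I'}$. By (4.1), the set $\{y:I(y)\subset I'\}$ is an allowed support for $\mathcal T_{I'}$. On each $P_0$-orbit we get the cube complex of the interval $[I(y),I]$, which is exact unless $I(y)=I$. This proves exactness.

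By $j$-acyclicity, (4.5) stays exact after applying $j$. We claim that
$$j(\mathcal T_{I'}C)\text{ is acyclic for }I'\neq\emptyset.\tag{4.6}$$

Put $\mathcal A=k[A_{I'}^+]$, a polynomial ring, and let $\widehat{\mathcal A}$ be the corresponding power series ring. The action of $\mathcal A$ on $\mathcal T_{I'}^{P_a}$ through the $U_z$ extends to $\widehat{\mathcal A}$. Indeed, $U_zf$ is supported in $\Omega zA_{I'}^+Y_0$ with $\Omega\subset P$ and $Y_0$ independent of $z$, so the infinite sums are locally finite by (C2). We obtain a natural map
$$\widehat{\mathcal A}\otimes_{\mathcal A}\mathcal T_\emptyset^{P_a}[U^{-1}]\longrightarrow\mathcal T_{I'}^{P_a}[U^{-1}]=\varinjlim_{N_0}\mathcal T_{I'}^{M_aN_0},\tag{4.7}$$
where $N_0$ runs over the groups $z^{-1}N_az$. We check that it is a quasi-isomorphism for each $V$.

Fix $Y_0$. Suppose $nm\in NM_a$ takes a point of $zY_0$ into $z'Y_0$, with $z,z'\in A_{I'}^+$. Then $z'^{-1}nmz$ lies in a compact subset of $P$ depending only on $Y_0$. Hence so does its $N$-component $z'^{-1}nz'$. If $N_0$ is large in terms of $Y_0$, it follows that $n\in z'N_0z'^{-1}\subset N_0$.

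So the $M_aN_0$-orbits and the $M_aN$-orbits meeting $A_{I'}^+Y_0$ correspond bijectively, with the same stabilizers. By (4.2) and Shapiro's lemma, the cohomology of the right side of (4.7) consists of the families in
$$\prod_{y\in M_aN\backslash Y}H^*((M_aN)_y,k)$$
supported in the image of some $A_{I'}^+Y_0$. For $\mathcal T_\emptyset$ we get the finitely supported families. The group $A_I$ acts freely on the index set, and each factor is finite-dimensional. So the first space is obtained from the second by applying $\widehat{\mathcal A}\otimes_{\mathcal A}-$. Since $\widehat{\mathcal A}$ is flat over $\mathcal A$, the map (4.7) is a quasi-isomorphism.

For $C$, the left side of (4.7) has cohomology $\widehat{\mathcal A}\otimes_{\mathcal A}H^*(M_a,J_PC)$. This is zero, because $H^*(M_a,J_PC)$ is finite-dimensional and the variables act invertibly on it. Letting $a\to\infty$ proves (4.6).

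Now (4.4)–(4.6) and Step 3 show that the stalk of $H^i(\partial_IC)$ is $M$-isomorphic to $H^{i+|I|}(J_PC)$. In particular this stalk is an admissible $\bar P$-representation $\sigma$.

The group $\bar N$ acts trivially on such a $\sigma$. Indeed, for $z\in A^+$ the subspace $z\sigma^{M_a\bar N_a}\subset\sigma^{M_a\bar N_a}$ has full dimension and is fixed by $z\bar N_az^{-1}$. This proves (4.3).

**Step 5: conclusion.** By Step 1 and (4.3), the cone of $C\to\mathcal S_\Delta C$ is admissible, and its cohomology has filtrations as in (2). So
$$\pi_0=\ker\big(H^0(C)\to H^0(\mathcal S_\Delta C)\big)$$
satisfies (2).

Let $\widehat C$ be the complex with pseudocompact terms $\widehat V=k^Y$. The space $\widehat V$ is naturally dual to $\operatorname{Hom}_G(V,C_c^\infty(G))$, and the higher Ext groups from $V$ to $C_c^\infty(G)$ vanish. Hence
$$H^{-i}(\widehat C)=\operatorname{Ext}^i_G(C,C_c^\infty(G))^\vee.$$
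By Lemma 2.1(2), this is zero for $i>r$.

By (C1), $\mathcal S_\Delta(V)$ consists of all smooth vectors in the complex of continuous maps $G^{\bullet+1}\to\widehat V$. So for a uniform open $K$ we have $H^*(K,\mathcal S_\Delta C)=H^*(K,\widehat C)$. Thus
$$H^*(K,C)\to H^*(K,\widehat C)$$
has finite-dimensional kernel and cokernel. The source has countable dimension. The target is pseudocompact, so its dimension is finite or uncountable. Both are therefore finite-dimensional. It follows that $C$ is admissible and that each $H^i(\widehat C)$ is finitely generated over $\Lambda=k[[K]]$.

For a finitely generated $\Lambda$-module $Q$, put $S^n(Q)=\varinjlim H^n(K',Q)$, the limit being over shrinking open subgroups $K'$. Poincaré duality gives
$$S^n(Q)\cong\operatorname{Tor}^\Lambda_{d-n}(C^\infty(K),Q)\cong\operatorname{Ext}_\Lambda^{d-n}(Q,\Lambda)^\vee,\qquad d=\dim K.$$
So $\delta(S^n(Q))\le n$ by (Q1). The hypercohomology spectral sequence filters $H^0(\mathcal S_\Delta C)$ by subquotients of the $S^n(H^{-n}\widehat C)$ with $0\le n\le r$. This proves (1). ∎

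## 5. The lower bound: proof of Theorem C

As in Joseph's proof of Bernstein's inequality for Weyl algebras, we count independent operators on a finite-dimensional quotient. Heisenberg subgroups supply most of them (compare [Wa]). The rest come from a quantitative relative of Ardakov's rigidity theorem [Ar], which we prove by a Stone–Weierstrass argument.

### 5.1. Invariant ideals

Let $E/\mathbb Q_p$ be finite with ring of integers $\mathcal O$. Let $R=k[[\mathcal O]]$ be the Iwasawa algebra of the additive group, with maximal ideal $\mathfrak n$ and group elements $[w]$. Put $X=[1]-1$. Fix $c\geq1$. For $a\in p^c\mathcal O$, let $\gamma_a$ be the automorphism $[w]\mapsto[(1+a)w]$ of $R$.

**Lemma 5.1.** *There is a constant $B_0>1$ with the following property. If $n\ge1$ and $g\in R$ has nonzero image in $k[\mathcal O/p^n\mathcal O]$, then the ideal generated by all the $\gamma_a(g)$ meets $X^T+\mathfrak n^{T+1}$ for some $T\le B_0^n$.*

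*Proof.* Extend the $\mathfrak n$-adic valuation $\operatorname{ord}$ to $R[1/X]$. The functions $\chi_a(w)=[aw]$, for $a\in p^c\mathcal O$, span a translation-invariant $R[1/X]$-algebra $\mathcal F$ of functions $\mathcal O\to R[1/X]$.

Say that $\varphi\in\mathcal F$ has *cost* at most $T$ if $X^T\varphi\in\sum_a R\chi_a$. Then $\operatorname{ord}\varphi\ge-T$ everywhere. Write $\equiv$ for congruence modulo $\operatorname{ord}\geq1$.

*First we find $\varphi_0\in\mathcal F$ with $\varphi_0\equiv1_{p\mathcal O}$.* For $v\in\mathcal O\setminus p\mathcal O$ put
$$\psi_v=1-(\chi_{p^{c+1}/v}-1)/X^{p^{c+1}}.$$
For $w\in v\mathcal O$ we have $\psi_v(w)=1-\big(([w/v]-1)/X\big)^{p^{c+1}}$. So $\operatorname{ord}\psi_v\geq0$ on $v\mathcal O$, $\psi_v\equiv0$ on $v(1+p\mathcal O)$, and $\psi_v\equiv1$ on $p^2\mathcal O$.

Let $e_E$ be the ramification index. For $0\le i<e_E$, let $\Psi_i$ be the product of the $\psi_v$ over representatives $v$, modulo $1+p\mathcal O$, of the elements of valuation $i$. Put
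$$\Psi=\prod_i\Psi_i^{m_i},\qquad m_0\gg m_1\gg\cdots\gg m_{e_E-1}=1.$$
At a point of valuation $i<e_E$, the earlier factors have $\operatorname{ord}\geq0$, the factor $\Psi_i^{m_i}$ has $\operatorname{ord}\geq m_i$, and the later factors are bounded below independently of $m_i$. So $\Psi\equiv0$ off $p\mathcal O$. Also $\operatorname{ord}\Psi\geq0$ everywhere, and $\Psi\equiv1$ on $p^2\mathcal O$. We may therefore take
$$\varphi_0(w)=1-\prod_{v\in p\mathcal O/p^2\mathcal O}\big(1-\Psi(w-v)\big).$$

*Next we rescale.* Write $\varphi_0=\sum c_a\chi_a$ with $X^{T_0}c_a\in R$, and put $\varphi_n=\sum c_a^{p^n}\chi_a$. This has cost at most $p^nT_0$, and $\varphi_n(p^nw)=\varphi_0(w)^{p^n}$.

Fix a power $t\geq p(T_0+1)$ of $p$. Define $\eta_1=\varphi_0$ and $\eta_{n+1}=\eta_n^t\varphi_n$. Then
$$\operatorname{ord}(\eta_n-1_{p^n\mathcal O})\geq p^{n-1}$$
by induction. On $p^n\mathcal O$, the inductive step follows from the formula for $\varphi_n(p^nw)$. Off $p^n\mathcal O$, it follows from $tp^{n-1}-p^nT_0\geq p^n$. The cost of $\eta_n$ is at most $T=nT_0t^{n-1}$, which is at most $B_0^n$ for a suitable $B_0$.

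*Finally we integrate.* View $g$ as a $k$-valued measure on $\mathcal O$. Some coset of $p^n\mathcal O$ has measure $\lambda\neq0$. Let $\eta$ be the translate of $\eta_n$ to that coset, and write $X^T\eta=\sum r_a\chi_a$ with $r_a\in R$. Then
$$\sum_a r_a\gamma_a(g)=\int X^T\eta(w)[w]\,dg(w)\in\lambda X^T+\mathfrak n^{T+1}.\qquad∎$$

### 5.2. Lie theory

Let $G$ be as in Theorem C, and regard $\mathfrak g$ as a simple $\mathbb Q_p$-Lie algebra. Let $\theta$ be the highest relative root. The coroot $\theta^\vee$ grades $\mathfrak g=\mathfrak g_{-2}\oplus\dots\oplus\mathfrak g_2$, with $\mathfrak g_2=\mathfrak g_\theta$. Recall that every nonzero element of a root space $\mathfrak g_\beta$ belongs to an $\mathfrak{sl}_2$-triple with semisimple element $\beta^\vee$.

**Lemma 5.2.**

1. *There is an integer $\kappa\geq r-1$ such that every nonzero $e\in\mathfrak g_\theta$ spans the centre of a $(2\kappa+1)$-dimensional Heisenberg subalgebra of $\mathfrak g_1\oplus\mathfrak g_2$.*
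2. *If $\dim\mathfrak g_\theta=1$, one can take $\kappa\geq r$, unless $G$ is $\mathrm{SL}_{r+1}(\mathbb Q_p)$ or $\mathrm{Sp}_{2r}(\mathbb Q_p)$.*
3. *If $\dim\mathfrak g_\theta\geq2$, some subspace $E\subset\mathfrak g_\theta$ has the structure of a field extension $E\neq\mathbb Q_p$ with the following property. For any open subgroup $K$ and all large $c$, multiplication by each element of $1+p^c\mathcal O_E$ is induced by an element of $\operatorname{Ad}K$.*

*Proof.* (1) The roots not orthogonal to $\theta$ span the ambient space of the irreducible root system. So there are at least $r-1$ pairs $\{\beta,\theta-\beta\}$ of distinct roots of degree one. For each pair choose $0\neq x\in\mathfrak g_\beta$. Since $\langle\theta,\beta^\vee\rangle>0$, $\mathfrak{sl}_2$-theory gives $y\in\mathfrak g_{\theta-\beta}$ with $[x,y]=e$. Elements from different pairs commute.

(2) The same argument shows that the bracket is a symplectic form on $\mathfrak g_1$. So we may take $\kappa=\frac12\dim\mathfrak g_1$. The number of roots of degree one is $2r-1$ in type $BC_r$. In the reduced types it is $2h^\vee-4$, where $h^\vee$ is the dual Coxeter number.

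Thus $\kappa=r-1$ forces type $A_r$ or $C_r$, with all root spaces of degree one or two being lines. Every root is Weyl-conjugate to one of these, so all root spaces are lines. Hence $F=\mathbb Q_p$ and $G$ is split.

(3) Take a triple $(e_0,\theta^\vee,f_0)$. By the Tits construction, $x\circ y=\frac12[[x,f_0],y]$ makes $\mathfrak g_2$ a Jordan algebra with unit $e_0$. Let $E$ be the unital subalgebra generated by an element outside $\mathbb Q_pe_0$. It is commutative and associative.

For $0\neq y\in E$, the quadratic operator $\frac14(\operatorname{ad}y)^2(\operatorname{ad}f_0)^2$ is bijective on $\mathfrak g_2$ by $\mathfrak{sl}_2$-theory. It acts on $E$ as multiplication by $y^2$, so $E$ is a field. For small $y$, the element $\exp(\frac12[y,f_0])$ lies in $K$ and acts on $E$ as multiplication by $\exp y$. ∎

If $\dim\mathfrak g_\theta=1$, put $E=\mathfrak g_\theta\cong\mathbb Q_p$. By Lemma 5.2, Theorem C follows from the next statement.

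**Proposition 5.3.** *We have $\delta(Q)\geq\kappa+1$. If $E\neq\mathbb Q_p$, then $\delta(Q)\geq\kappa+2$.*

*Proof.* We may replace $K$ by an open subgroup. Finitely many $G$-conjugates of $E$ span $\mathfrak g$. So we may take $K=\exp L$ uniform, with $L$ the sum of the corresponding conjugates of a lattice $p^{b_0}\mathcal O_E$. Put $\Lambda=k[[K]]$.

Units span $\mathcal O_E$ additively. So the commutative ring $\operatorname{gr}\Lambda$ is generated by the degree-one symbols of elements $\exp(e)-1$, with $e$ conjugate to an element of $p^{b_0}\mathcal O_E^\times$. As $\dim Q=\infty$, one of these symbols acts non-nilpotently on $\operatorname{gr}Q$. After conjugating, we may assume that this $e$ lies in $p^{b_0}\mathcal O_E^\times$ and that $\mathcal O_Ee\subset L$.

Embed $R=k[[\mathcal O_E]]$ in $\Lambda$ by $[w]\mapsto\exp(we)$. Then $\mathfrak n\subset\mathfrak m$, and
$$X^nQ\not\subset\mathfrak m^{n+1}Q\quad\text{for all }n.\tag{5.1}$$

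Let $s$ be a large power of $p$, and put
$$W=Q/\mathfrak m^{2s}Q,\qquad\mathfrak b=\operatorname{Ann}_\Lambda W,\qquad\mathfrak a=\{g\in R:X^sg\in\mathfrak b\}.$$
By (5.1), the ideal $\mathfrak a$ does not meet $X^T+\mathfrak n^{T+1}$ for any $T<s$.

*Operators from $R$.* We choose $g_1,\dots,g_\nu\in R$ such that
$$\textstyle\sum_i b_ig_i\notin\mathfrak a\quad\text{whenever the }b_i\in k[[X]]\text{ are not all divisible by }X.\tag{5.2}$$
If $E=\mathbb Q_p$, take $\nu=1$ and $g_1=1$.

Suppose $E\ne\mathbb Q_p$. For a suitable $c$, the $\gamma_a$ are induced by inner automorphisms of $\Lambda$, by Lemma 5.2(3). Since $\gamma_a(X)-X\in\mathfrak n^2$, we have $\gamma_a(X)^s-X^s\in\mathfrak m^{2s}\subset\mathfrak b$. So $\mathfrak a$ is stable under the $\gamma_a$.

Let $n$ be maximal with $B_0^n<s$. By Lemma 5.1, $\mathfrak a$ maps to zero in $k[\mathcal O_E/p^n\mathcal O_E]$. Let $1,w_1$ be part of a $\mathbb Z_p$-basis of $\mathcal O_E$. Then the elements $g_i=[iw_1]$, for $1\le i\le\nu=p^n$, satisfy (5.2). Here $\nu\geq s^\varepsilon/p$ for a constant $\varepsilon>0$.

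*Operators from the Heisenberg group.* Lemma 5.2(1) gives $x_1,\dots,x_\kappa,y_1,\dots,y_\kappa\in K$ that centralize $R$. They commute with each other, except that the commutator of $x_i$ and $y_i$ is $q=[p^b]$ for a fixed $b$.

Let $\ell=p^m$ be maximal with $2(\kappa+1)p^bm\ell\le s/2$. Then $\ell$ is at least a constant times $s/\log s$. For $u\in\{0,\dots,\ell-1\}^{2\kappa}$ put $h_u=\prod_i x_i^{u_i}y_i^{u_{\kappa+i}}$. There are inner automorphisms $\rho_1,\dots,\rho_{2\kappa}$ of $\Lambda$, trivial on $R$, with $\rho_i(h_u)=q^{u_i}h_u$.

Suppose $\sum_uh_uf_u\in\mathfrak b$ with $f_u\in R$. Fix $u$, and apply the operator
$$\prod_{i}\ \prod_{0\le v<\ell,\ v\neq u_i}(\rho_i-q^v).$$
It preserves $\mathfrak b$ and kills all terms but one. It multiplies $h_uf_u$ by a unit times $X^T$, where
$$T=\sum_i\sum_{v\neq u_i}p^{\,b+v_p(v-u_i)}\le2\kappa p^bm\ell\le s/2.$$
So $X^Tf_u\in\mathfrak b$.

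Put $t=\lfloor s/2\rfloor$. Combining this with (5.2), we find that every $k[[X]]$-linear relation among the operators $h_ug_i$ on $W$ has all its coefficients divisible by $X^{t+1}$.

*Counting.* These operators commute with $X$. So the $X^th_ug_i$ generate a $k[[X]]$-submodule of $X^t\operatorname{End}_{k[[X]]}(W)$ that needs $\ell^{2\kappa}\nu$ generators.

Let $\mu$ be the number of Jordan blocks of $X$ on $W$ of size greater than $t$. Then $X^t\operatorname{End}_{k[[X]]}(W)$ is generated by $\mu^2$ elements, and hence so is each of its submodules. Also $\mu\le2\dim W/s=O(s^{\delta(Q)-1})$. Therefore
$$\nu\,(s/\log s)^{2\kappa}=O(s^{2\delta(Q)-2}).$$
Letting $s\to\infty$ gives $\delta(Q)\geq\kappa+1$, with strict inequality if $E\neq\mathbb Q_p$. Since $\delta(Q)$ is an integer, the proposition follows. ∎

## 6. Proofs of Theorems A and B

Let $G=\prod G_i$ be simply connected, with simple factors $G_i$ of ranks $r_i$. An irreducible admissible representation $\tau$ of $G$ is a tensor product $\bigotimes\tau_i$ of irreducible admissible representations. For two factors, choose an irreducible $\tau_1$ inside the admissible $G_1$-representation $\tau^{K_2}$, where $K_2\subset G_2$ is open and pro-$p$. Then $\operatorname{End}\tau_1=k$ and $\tau=\tau_1\otimes\operatorname{Hom}_{G_1}(\tau_1,\tau)$. We have $\delta(\tau)=\sum\delta(\tau_i)$.

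An isotropic $G_i$ has no proper open normal subgroup, by the theorems of Platonov and Tits. So for such a factor $\tau_i$ is either trivial or infinite-dimensional.

**Proof of Theorem B.** By Lemma 2.2 we may assume that $G$ is semisimple and simply connected. By Lemma 2.1, $\pi$ is of finite type. By Lemma 3.2, Proposition 4.1 applies to it. Supersingularity and (Q2) force $\pi_0=0$, so $\delta(\pi)\le r$.

Write $\pi=\bigotimes\tau_i$. For isotropic $G_i$, the factor $\tau_i$ is nontrivial, since otherwise $\pi$ would embed in a proper parabolic induction. Theorem C gives $\delta(\tau_i)\geq r_i$. As $\sum r_i=r$, equality holds for every $i$. Theorem C now gives the conclusion. ∎

**Proof of Theorem A.** The implication (3)⇒(2) is Lemma 3.1. The equivalence (1)⇔(2) follows from Lemmas 2.1 and 2.2. For (2)⇒(3) we prove a stronger statement by induction on $r$:

> Under $(*)$, every admissible complex $C$ of finite type has principal cohomology.

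Condition $(*)$ passes to Levi subgroups, to $G'$ and to its factors. By Lemma 2.2 we may assume that $G$ is semisimple and simply connected. If $r=0$, then $G$ is compact and the cohomology is finite-dimensional. Let $r\geq1$.

Shift so that $H^i(C)=0$ for $i<0$, and put $\pi=H^0(C)$. If $\pi'\subset\pi$ is principal, then the cone of $\pi'\to C$ is again admissible of finite type, by Lemma 3.1. Passing to this cone replaces $\pi$ by $\pi/\pi'$ and changes no other cohomology group. We call this *removing* $\pi'$. It suffices to reach $\pi=0$ after finitely many removals, because we can then move on to the next degree.

By Lemma 3.2 and the induction hypothesis, $J_PC$ has principal cohomology for every proper $P$. So the subrepresentation $\pi_0$ of Proposition 4.1 is principal. After removing it, we have $\delta(\pi)\le r$.

*Claim: if $G=G_1\times H$ with $G_1$ simple and isotropic, then $\pi^{G_1}$ is principal.*

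Choose $\Gamma\subset G_1$ as in (Q3). The chain complex $\mathcal X_\bullet$ of the building of $G_1$ is a finite free resolution of $k$ over $k[\Gamma]$, of length $r_1$. Consider the complex of $H$-representations
$$C_\Gamma=\mathcal X_\bullet\otimes_{k[\Gamma]}C.$$
It is of finite type, because $\Gamma$ acts freely with finitely many orbits on each $G_1/K_1$.

For a proper standard parabolic $P$ of $H$ we have $J_PC_\Gamma=\mathcal X_\bullet\otimes_{k[\Gamma]}J_{G_1\times P}C$. The cohomology of $J_{G_1\times P}C$ is principal. So it has finitely many constituents $\tau_1\otimes\tau_2$, and each $\tau_1$ is $\mathrm{FP}_\infty$. Hence $H_*(\Gamma,\tau_1)$ is finite-dimensional, and $J_PC_\Gamma$ is admissible.

By Proposition 4.1, $C_\Gamma$ is admissible. By induction its cohomology is principal. Its cohomology in degree $-r_1$ is $H_{r_1}(\Gamma,\pi)$. Since top-degree homology is left exact, this contains $H_{r_1}(\Gamma,k)\otimes\pi^{G_1}$. As $H_{r_1}(\Gamma,k)\ne0$, the claim follows.

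Now remove the $G_i$-invariants for each isotropic factor in turn. The quotient $\pi/\pi^{G_i}$ has no $G_i$-invariants, since $G_i$ has no nonzero smooth homomorphism to $k$.

Invariants removed earlier do not reappear. Suppose $\pi^{G_1}=0$ and $v$ is $G_1$-invariant modulo $\pi^{G_2}$. Then $(g_2-1)v\in\pi^{G_1}=0$ for all $g_2\in G_2$, so $v\in\pi^{G_2}$.

We reach a $\pi$ with $\delta(\pi)\le r$ and no invariants under any isotropic factor. If $\pi\neq0$, it contains an irreducible $\bigotimes\tau_i$ with $\tau_i$ infinite-dimensional for every isotropic $G_i$. Under $(*)$, Theorem C gives $\delta(\tau_i)\geq r_i+1$ for each of these. Then $\delta(\pi)>r$, a contradiction. So $\pi=0$. ∎

**Remark 6.1.** Condition $(*)$ is necessary in Theorem A. If it fails, then $G'$ has a Levi subgroup $M$ with $M'=\mathrm{SL}_2(\mathbb Q_p)\times(\text{compact})$. By [Br] and Lemma 2.2, $M'$ has a finitely presented supersingular representation with trivial central character.

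Extend it trivially to the centre $Z_M$. Induce it from $Z_M\iota(M')$ to $M$, then parabolically to $G'$, and finally from $Z\iota(G')$ to $G$. The result is admissible and $\mathrm{FP}_\infty$ by Lemmas 2.1, 2.2 and 3.1. It is not principal, by the uniqueness of supersingular support [AHHV].
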